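\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title{\bf Tightness of Two-Dimensional Cover Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cover time of a Markov process is the first time at which it has visited all of its targets. We first prove a comparison theorem: an inequality between the mean hitting times of two processes passes to their mean cover times, with no multiplicative loss. We then use it to transfer the tightness theorem of Belius, Rosen and Zeitouni from Brownian motion on the round sphere to other two-dimensional processes. For the cover time $C_n$ of simple random walk on the torus $\Z_n^2$ we obtain
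\[
\E\Bigl|C_n-\frac4\pi n^2\log^2n+\frac2\pi n^2\log n\log\log n\Bigr|=O(n^2\log n).
\]
As a corollary, $\sqrt{C_n}/n-\frac{2}{\sqrt\pi}(\log n-\frac14\log\log n)$ is tight, which confirms the tightness conjectured by Bramson and Zeitouni. The corresponding statements hold for every mean-zero walk of finite range on the torus, and for Brownian motion on every closed Riemannian surface.
\end{abstract}

\section{Introduction}

How long a random walk needs to visit every vertex of a graph is one of the basic questions about finite Markov chains; see \cite[Chapter 6]{AF}. The two-dimensional case is especially delicate, because the times at which different points are first visited are correlated at every scale.

Let $\xi$ be a random vector in $\Z^2$ with mean zero whose support is finite and generates $\Z^2$, and let $\Sigma$ be its covariance matrix. We write $C_n(\xi)$ for the number of steps that the random walk on $\Z_n^2=(\Z/n\Z)^2$ with step distribution $\xi$ takes to visit all vertices. For simple random walk, $\Sigma=\frac12I$.

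By a \emph{closed surface} we mean a smooth, compact, connected two-dimensional Riemannian manifold $M$ without boundary. Let $d$ be its distance, $|M|$ its area, and $X$ Brownian motion on $M$, with generator $\frac12\Delta$ and any starting point. The \emph{$\varepsilon$-cover time} of $M$ is
\[
C_\varepsilon(M)=\sup_{p\in M}\,\inf\{t\ge0:\ d(X_t,p)\le\varepsilon\}.
\]
Throughout, logarithms are natural and
\[
m(n)=\sqrt2\Bigl(\log n-\frac14\log\log n\Bigr),\qquad b(n)=2\log^2n-\log n\log\log n .
\]

\begin{remark}\label{rem}
We have $m(n)^2=b(n)+o(\log n)$, and $|\sqrt c-m|\le|c-m^2|/m$ for $c\ge0$ and $m>0$. So an error of order $\log n$ around $b(n)$ gives an error of order one around $m(n)$ after taking square roots.
\end{remark}

The problem for simple random walk on $\Z_n^2$ was popularized by Wilf \cite{Wilf}. Zuckerman \cite{Zuck} showed that the mean cover time has order $n^2\log^2n$. In 2004, Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} proved that the cover time is $(4/\pi+o(1))n^2\log^2n$ with high probability, and that $C_\varepsilon(M)\sim(2|M|/\pi)\log^2\varepsilon$. Ding \cite{Ding} reduced the error on the lattice to $O(n^2\log n\log\log n)$. Belius and Kistler \cite{BK} identified the second-order term for Brownian motion on the flat torus, and Abe \cite{Abe} did so for the lattice torus. The errors in these results are still of larger order than the conjectured fluctuations.

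Bramson and Zeitouni \cite{BZ09} proved that the square root of the normalized cover time of a regular tree is tight around its median, and conjectured the same for $\Z_n^2$. Belius, Rosen and Zeitouni \cite{BRZ} proved tightness, with the explicit centering, for Brownian motion on the round sphere. Louidor and Saglietti \cite{LS} proved tightness for planar lattice domains with wired boundary. To our knowledge, the lattice torus and general closed surfaces, including the flat torus, have remained open.

For Gaussian fields, the Sudakov--Fernique inequality moves estimates from one model to another. It is a main ingredient in the proof of tightness for the maximum of the planar Gaussian free field \cite{BZ12}. For cover times, Matthews \cite{Mat} gave bounds in terms of the largest and smallest hitting times. Ding, Lee and Peres \cite{DLP} proved a comparison theorem for reversible chains, which loses a constant factor. Neither is precise enough for tightness. Our first result is a comparison theorem without such a loss.

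In this paper a \emph{process} is a Feller process on a compact metric space or a discrete-time Markov chain on a finite set, with an arbitrary initial law. We allow time to be divided by a constant. A \emph{covering system} $\cX$ indexed by a finite set $V$ is a process $X$ together with nonempty closed \emph{targets} $A_x$, $x\in V$. We put $T_x=\inf\{t\ge0:X_t\in A_x\}$ and require $\sup_\omega\E_\omega T_x<\infty$. Define
\[
C(\cX)=\max_{x\in V}T_x,\qquad h^+_{\cX}(x,y)=\sup_{\omega\in A_x}\E_\omega T_y,\qquad h^-_{\cX}(x,y)=\inf_{\omega\in A_x}\E_\omega T_y .
\]

\begin{theorem}\label{thm:comp}
Let $\cX$ and $\cY$ be covering systems with the same index set $V$. If $h^+_{\cX}(x,y)\le h^-_{\cY}(y,x)$ for all distinct $x,y\in V$, then
\[
\E\,C(\cX)\le \E\,C(\cY)+\max_{x\in V}\E\,T_x,
\]
where $T_x$ refers to $\cX$.
\end{theorem}

Our second result determines two-dimensional cover times to the precision required for tightness.

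\begin{theorem}\label{thm:main}
Let $\xi$ and $M$ be as above, and let $(Z_n)$ be either of the sequences
\[
Z_n=\frac{\pi\sqrt{\det\Sigma}}{n^2}\,C_n(\xi),\qquad Z_n=\frac{\pi}{|M|}\,C_{1/n}(M).
\]
There is a constant $B$, depending only on $\xi$ or $M$, such that for all sufficiently large $n$,
\[
\E\,|Z_n-b(n)|\le B\log n
\]
and
\[
\PP\bigl(Z_n>b(n)+z\log n\bigr)\le4e^{-z/B}\qquad\text{for }0\le z\le\log n .
\]
\end{theorem}

Since $C_\varepsilon(M)$ is monotone in $\varepsilon$, Remark \ref{rem} gives the following corollary.

\begin{corollary}
For simple random walk on $\Z_n^2$, the random variables
\[
\frac{\sqrt{C_n}}{n}-\frac2{\sqrt\pi}\Bigl(\log n-\frac14\log\log n\Bigr)
\]
are bounded in $L^1$, and hence tight, as $n\to\infty$. For every closed surface $M$, the same holds as $\varepsilon\to0$ for
\[
\sqrt{C_\varepsilon(M)}-\sqrt{\frac{2|M|}{\pi}}\Bigl(\log\frac1\varepsilon-\frac14\log\log\frac1\varepsilon\Bigr).
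\]
\end{corollary}

The tightness theorem of \cite{BRZ} is an input to our proof, and we do not reprove it. We do not address convergence in law.

\section{Preliminaries}

This section lists the results that we quote and computes the hitting times that we need. We write $|x|$ for the Euclidean norm. Implicit constants may depend on $\xi$ and $M$, but not on $n$.

\begin{theorem}[\cite{BRZ}]\label{thm:BRZ}
For the round unit sphere $\mathbb S^2$, the random variables
\[
\sqrt{C_\varepsilon(\mathbb S^2)}-\sqrt{\frac{2|\mathbb S^2|}{\pi}}\Bigl(\log\frac1\varepsilon-\frac14\log\log\frac1\varepsilon\Bigr)
\]
are tight as $\varepsilon\to0$.
\end{theorem}

We also use the standard description of the Green function of a closed surface; see \cite[Chapter 4]{Aubin}.

\begin{lemma}\label{lem:green}
For a closed surface $M$ there is a function $G(z,p)$, smooth for $z\ne p$, such that
\[
\tfrac12\Delta_zG(z,p)=\frac1{|M|}\quad\text{and}\quad G(z,p)=\frac1\pi\log\frac1{d(z,p)}+O(1),
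\]
uniformly over $z\neq p$.
\end{lemma}

The next two estimates are standard, and we include their short proofs.

\begin{lemma}\label{lem:hitM}
Let $T$ be the time at which Brownian motion on $M$ hits the closed ball of radius $\rho>0$ around $p$. Uniformly over $d(z,p)\ge\rho$,
\[
\frac{\pi}{|M|}\,\E_zT=\log\frac{d(z,p)}{\rho}+O(1).
\]
\end{lemma}

\begin{proof}
The function $G(\cdot,p)$ is smooth and bounded outside the open ball. Dynkin's formula gives $\E_z(T\wedge t)=|M|\bigl(\E_zG(X_{T\wedge t},p)-G(z,p)\bigr)$. Let $t\to\infty$, note that $d(X_T,p)=\rho$, and apply Lemma \ref{lem:green}.
\end{proof}

\begin{lemma}\label{lem:hitZ}
For the walk on $\Z_n^2$ with step distribution $\xi$, uniformly over nonzero $x\in(-n/2,n/2]^2\cap\Z^2$,
\[
\frac{\pi\sqrt{\det\Sigma}}{n^2}\,\E_xT_0=\log|x|+O(1).
\]
\end{lemma}

\begin{proof}
Let $\phi(\theta)=\E e^{i\theta\cdot\xi}$ and $Q(\theta)=\theta^{\mathrm T}\Sigma\theta$. Below, $k$ runs over the nonzero points of $(-n/2,n/2]^2\cap\Z^2$. The function
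\[
f(x)=\sum_k\frac{1-e^{2\pi ik\cdot x/n}}{1-\phi(2\pi k/n)}
\]
satisfies $f(0)=0$ and $f(x)-\E f(x+\xi)=1$ for $x\ne0$ in $\Z_n^2$. Hence $f(x)=\E_xT_0$.

On $[-\pi,\pi]^2$ we have $1-\phi(\theta)=Q(\theta)/2+O(|\theta|^3)$. Since the support of $\xi$ generates $\Z^2$, we also have $|1-\phi(\theta)|\ge c|\theta|^2$ for some $c>0$. Therefore $1/(1-\phi(\theta))=2/Q(\theta)+O(1/|\theta|)$, and
\begin{equation}\label{eq:fourier}
\frac{f(x)}{n^2}=\frac1{2\pi^2}\sum_k\frac{1-e^{2\pi ik\cdot x/n}}{Q(k)}+O(1).
\end{equation}
Put $R=n/|x|$. The terms with $|k|\le R$ contribute $O\bigl(\sum_{|k|\le R}1/(R|k|)\bigr)=O(1)$. Comparison with an integral gives
\[
\sum_{|k|>R}\frac1{Q(k)}=\frac{2\pi}{\sqrt{\det\Sigma}}\log|x|+O(1).
\]

It remains to bound $\sum_{|k|>R}e^{2\pi ik\cdot x/n}/Q(k)$. We may assume $|x_1|\ge|x_2|$. Then the sum of $e^{2\pi ik_1x_1/n}$ over any interval of integers $k_1$ is $O(R)$. For fixed $k_2$, the admissible $k_1$ split into a bounded number of intervals on which $1/Q(k)$ is monotone. By Abel summation, the sum over $k_1$ is $O\bigl(R/\max\{R,|k_2|\}^2\bigr)$. Summing over $k_2$ gives $O(1)$, and the lemma follows from \eqref{eq:fourier}.
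\end{proof}

\section{Proof of Theorem \ref{thm:comp}}

Matthews \cite{Mat} bounds the cover time by waiting for the targets in a uniformly random order. We use his decomposition, but take the order from an independent run of the other process. The two processes then wait for the same targets, in opposite orders.

Fix an enumeration of $V$. Given a covering system $\cX$, write $x\prec y$ if $T_x<T_y$, or if $T_x=T_y$ and $x$ precedes $y$ in the enumeration. We call $\prec$ the \emph{visiting order} of $\cX$.

Let $\lhd$ be a second total order on $V$. An element $x$ is \emph{extreme} if no $y$ satisfies both $x\prec y$ and $x\lhd y$. This definition is symmetric in the two orders. List the extreme elements as $x_1\prec\cdots\prec x_k$. Then
\begin{equation}\label{eq:reverse}
x_k\lhd x_{k-1}\lhd\cdots\lhd x_1 .
\end{equation}
The $\lhd$-largest element of a nonempty final segment of $(V,\prec)$ is extreme, and no earlier element of that segment is extreme. Consequently:
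\begin{itemize}
\item[(a)] $x_1$ is the $\lhd$-largest element of $V$;
\item[(b)] for $i<k$, $x_{i+1}$ is the $\lhd$-largest element of $\{y:x_i\prec y\}$;
\item[(c)] $x_k$ is the $\prec$-largest element of $V$.
\end{itemize}

\begin{lemma}\label{lem:identity}
Let $\lhd$ be a random total order independent of $X$, and put $g(\omega,y)=\E_\omega T_y$. Then
\[
\E\,C(\cX)=\E\Bigl[g(X_0,x_1)+\sum_{i=1}^{k-1}g\bigl(X_{T_{x_i}},x_{i+1}\bigr)\Bigr].
\]
\end{lemma}

\begin{proof}
By independence we may condition on $\lhd$. Then $x_1$ is deterministic, by (a). For $x\in V$, let $E_x$ be the event that $x$ is extreme and is not $\prec$-largest. On $E_x$, let $s(x)$ be the $\lhd$-largest element of $\{y:x\prec y\}$. By (b) and (c),
\[
C(\cX)=T_{x_1}+\sum_{x\in V}\mathbf 1_{E_x}\bigl(T_{s(x)}-T_x\bigr).
\]
The set $\{y:x\prec y\}$ is determined by the path up to time $T_x$. Hence so are $E_x$ and $s(x)$. On $E_x$, the target $A_{s(x)}$ is not visited strictly before $T_x$, so $T_{s(x)}-T_x$ is its hitting time for the path shifted by $T_x$. The strong Markov property at $T_x$ gives
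\[
\E\bigl[\mathbf 1_{E_x}(T_{s(x)}-T_x)\bigr]=\E\bigl[\mathbf 1_{E_x}\,g(X_{T_x},s(x))\bigr].
\]
Summing over $x$ completes the proof.
\end{proof}

If $\lhd$ is uniformly random, then $\E k=1+\frac12+\cdots+\frac1{|V|}$. Lemma \ref{lem:identity} then gives Matthews's bound
\begin{equation}\label{eq:matthews}
\E\,C(\cX)\le(1+\log|V|)\,\sup_{\omega,y}\E_\omega T_y .
\end{equation}

\noindent\textbf{Proof of Theorem \ref{thm:comp}}.
Run the two processes independently. Let $\prec$ and $\lhd$ be the visiting orders of $\cX$ and $\cY$, and let $x_1\prec\cdots\prec x_k$ be the extreme elements. The targets are closed, so $X_{T_x}\in A_x$. Also $x_1$ is independent of $X$. Lemma \ref{lem:identity} therefore gives
\[
\E\,C(\cX)\le\max_{x\in V}\E\,T_x+\E\sum_{i=1}^{k-1}h^+_{\cX}(x_i,x_{i+1}).
\]
Now apply Lemma \ref{lem:identity} to $\cY$, with $\prec$ as the independent order. The extreme elements are the same, and by \eqref{eq:reverse} they appear in the order $x_k,\ldots,x_1$. Dropping the nonnegative first term, we obtain
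\[
\E\,C(\cY)\ge\E\sum_{i=1}^{k-1}h^-_{\cY}(x_{i+1},x_i).
\]
Both expectations are over the same joint law, and the hypothesis compares the two sums term by term. \qed

\begin{remark}
The same argument removes the unspecified constant from the comparison theorem of \cite{DLP}. Consider two irreducible reversible chains on $V$, both started at $v$, with the single states as targets. Suppose that their commute times satisfy $\kappa\le\lambda\kappa'$.

By Lemma \ref{lem:identity}, the mean time for the first chain to cover $V$ and return to $v$ is the expected sum of its hitting times around the closed tour $v,x_1,\ldots,x_k,v$. For the second chain it is the expected sum around the reversed tour. For a reversible chain, the sum of the hitting times around a closed tour is half the sum of the commute times \cite{CTW}. Hence the mean cover-and-return time of the first chain is at most $\lambda$ times that of the second. In particular, the worst-case mean cover times satisfy $t_{\rm cov}\le2\lambda\,t'_{\rm cov}$.
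\end{remark}

\section{Proof of Theorem \ref{thm:main}}

The proof has four steps. We first isolate the property of hitting times that all our models share (Lemma \ref{lem:models}). We then use Theorem \ref{thm:comp} to show that the largest of several independent cover times in one model is, in mean, essentially at most a single cover time in any other model at a finer scale (Lemma \ref{lem:copies}). Applied to the sphere and itself, this turns Theorem \ref{thm:BRZ} into an estimate of the mean (Lemma \ref{lem:sphere}). Finally, comparing any model with the sphere in both directions controls its mean and its fluctuations together (Lemma \ref{lem:general}).

Controlling fluctuations through the mean of the maximum of independent copies is an idea of Dekking and Host \cite{DH}. It was applied to the Gaussian free field in \cite{BDZ,BZ12}.

For each sufficiently large integer $n$, let $X^n$ be a process and let $Z_n\ge0$ be a random variable determined by its path. We call $(Z_n)$ \emph{logarithmic} if there is an integer $K\ge1$ such that the following hold for all sufficiently large $n$.
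\begin{itemize}
\item[(U)] There is a covering system $\mathcal U_n$ with process $X^n$, indexed by a subset of $\{0,\ldots,Kn\}^2$, such that $Z_n\le C(\mathcal U_n)$ and, for all distinct indices $x,y$,
\[
h^+_{\mathcal U_n}(x,y)\le\log|x-y|+K,\qquad \sup_\omega\E_\omega T_y\le\log n+K .
\]
\item[(L)] There is a covering system $\mathcal L_n$ with process $X^n$, indexed by $\{0,\ldots,\lfloor n/K\rfloor\}^2$, such that $Z_n\ge C(\mathcal L_n)$ and, for all distinct indices $x,y$,
\[
h^-_{\mathcal L_n}(x,y)\ge\log|x-y|-K .
\]
\end{itemize}
Both conditions remain true when $K$ is increased. By (U) and \eqref{eq:matthews},
\begin{equation}\label{eq:apriori}
\E Z_n=O(\log^2n).
\end{equation}

\begin{lemma}\label{lem:models}
Both sequences in Theorem \ref{thm:main} are logarithmic.
\end{lemma}

\begin{proof}
For the walk, divide time by $n^2/(\pi\sqrt{\det\Sigma})$ and take single vertices as targets. For (U), use all vertices, indexed by $\{0,\ldots,n-1\}^2$. Their distance on the torus is at most $|x-y|$. For (L), use the vertices in $\{0,\ldots,\lfloor n/2\rfloor\}^2$. Their distance on the torus equals $|x-y|$. Both conditions follow from Lemma \ref{lem:hitZ}.

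For the surface, divide time by $|M|/\pi$. By compactness there are maps $\varphi_0,\ldots,\varphi_{q-1}:[0,1]^2\to M$ whose images cover $M$, and an integer $\ell\ge1$, such that
\[
\ell^{-1}|u-v|\le d(\varphi_i(u),\varphi_i(v))\le\ell|u-v|\qquad\text{for all }i,u,v.
\]

To verify (U), put $r=2\ell n$ and $\rho=1/(2n)$. For $0\le i<q$ and $u\in\{0,\ldots,r\}^2$, give the point $p_x=\varphi_i(u/r)$ the index $x=u+(2ri,0)$. Let $A_x$ be the closed ball of radius $\rho$ around $p_x$. Every point of $M$ lies within $\ell/r=\rho$ of some $p_x$. Hence a path that meets every $A_x$ comes within $1/n$ of every point of $M$.

If $x$ and $y$ belong to the same chart, then $d(p_x,p_y)\le\rho|x-y|$. Otherwise $|x-y|\ge r$, and so $d(p_x,p_y)\le\operatorname{diam}(M)\,\rho|x-y|$. In both cases $d(\omega,p_y)/\rho=O(|x-y|)$ for every $\omega\in A_x$. Moreover, $d(\omega,p_y)/\rho=O(n)$ for every $\omega\in M$. Since $\E_\omega T_y=0$ for $\omega\in A_y$, Lemma \ref{lem:hitM} gives (U).

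To verify (L), put $p_x=\varphi_0(3\ell x/n)$ for $x\in\{0,\ldots,\lfloor n/(3\ell)\rfloor\}^2$, and let $A_x$ be the closed ball of radius $1/n$ around $p_x$. All these balls are visited by the time the surface is $(1/n)$-covered. For $x\ne y$ and $\omega\in A_x$,
\[
d(\omega,p_y)\ge\frac{3|x-y|-1}{n}\ge\frac{2|x-y|}{n}.
\]
Lemma \ref{lem:hitM} gives (L).
\end{proof}

\begin{lemma}\label{lem:copies}
Let $(Z_n)$ and $(W_n)$ be logarithmic. There is an integer $K_1$ such that, for all sufficiently large $n$, all integers $j\ge1$ and all $N\ge K_1jn$,
\[
\E\max_{1\le i\le j^2}Z_n^{(i)}\le\E W_N+2\log n,
\]
where the $Z_n^{(i)}$ are independent copies of $Z_n$.
\end{lemma}

\begin{proof}
Choose $K$ that works for both sequences, and put $J=\lceil e^{2K}\rceil$ and $K_1=2JK^2$. Let $\mathcal U_n$ be the system in (U) for $Z_n$, with index set $V$ and targets $A_x$. Let $\mathcal L_N$ be the system in (L) for $W_N$.

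Run $j^2$ independent copies of the process of $\mathcal U_n$, labelled by $a\in\{0,\ldots,j-1\}^2$, and regard them as one process on the product space. For $x\in V$, let the target with index $(x,a)$ be the set of states whose $a$-th coordinate lies in $A_x$. This defines a covering system $\cX$ with $C(\cX)\ge\max_iZ_n^{(i)}$. The hitting time of the target $(y,a')$ depends only on the $a'$-th coordinate. So, for distinct indices, (U) gives
\begin{equation}\label{eq:upper}
h^+_{\cX}\bigl((x,a),(y,a')\bigr)\le
\begin{cases}\log|x-y|+K,&a=a',\\ \log n+K,&a\ne a'.\end{cases}
\end{equation}

Define $\iota(x,a)=J(x+2Kna)$. The coordinates of this point lie between $0$ and $2JKjn\le N/K$, so it is an index of $\mathcal L_N$. The distance between $\iota(x,a)$ and $\iota(y,a')$ equals $J|x-y|$ if $a=a'$, and is at least $JKn\ge Jn$ if $a\ne a'$. In particular, $\iota$ is injective.

Let $\cY$ be obtained from $\mathcal L_N$ by keeping only the targets in the image of $\iota$, indexed by the pairs $(x,a)$. Then $C(\cY)\le W_N$. Since $\log J\ge2K$, condition (L) shows that $h^-_{\cY}\bigl((y,a'),(x,a)\bigr)$ is at least the right side of \eqref{eq:upper}. Theorem \ref{thm:comp} now yields
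\[
\E\,C(\cX)\le\E\,C(\cY)+\log n+K\le\E W_N+2\log n
\]
for sufficiently large $n$.
\end{proof}

For a logarithmic sequence $(Z_n)$, let $Z_n'$ be an independent copy of $Z_n$, and define
\[
e_Z(n)=\E Z_n-b(n),\qquad \delta_Z(n)=\E|Z_n-Z_n'| .
\]
Then $\E\max\{Z_n,Z_n'\}=\E Z_n+\delta_Z(n)/2$. Apply Lemma \ref{lem:copies} with $j=2$, and put $D=2K_1$. Since $b(N)-b(n)=O(\log n)$ for $n\le N\le2Dn$, we obtain
\begin{equation}\label{eq:key}
e_Z(n)+\tfrac12\delta_Z(n)\le e_W(N)+O(\log n)\qquad\text{whenever }Dn\le N\le2Dn .
\end{equation}
Here $D$ and the implicit constant depend on the two sequences.

Let $S_n=\pi C_{1/n}(\mathbb S^2)/|\mathbb S^2|$. Theorem \ref{thm:BRZ} locates the median of $S_n$, but tightness alone does not locate the mean. The next lemma does so.

\begin{lemma}\label{lem:sphere}
$e_S(n)=O(\log n)$.
\end{lemma}

\begin{proof}
Let $\mu_n$ be a median of $S_n$. Theorem \ref{thm:BRZ} gives $\sqrt{\mu_n}=m(n)+O(1)$, and hence $\mu_n=b(n)+O(\log n)$. A median minimizes $c\mapsto\E|S_n-c|$, so
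\[
\delta_S(n)\ge\E|S_n-\mu_n|\ge|\E S_n-\mu_n|\ge|e_S(n)|-O(\log n).
\]
Substitute this into \eqref{eq:key} with $Z=W=S$. We obtain a constant $K_2>0$ such that, for all sufficiently large $n$,
\begin{equation}\label{eq:recursion}
e_S(N)\ge e_S(n)+\tfrac12|e_S(n)|-K_2\log n\qquad\text{whenever }Dn\le N\le2Dn .
\end{equation}

We first bound $e_S$ from above. Suppose that $e_S(n)\ge4K_2\log n$ for some $n\ge D^4$ in the range of \eqref{eq:recursion}. Then
\[
e_S(Dn)\ge\tfrac54e_S(n)\ge5K_2\log n\ge4K_2\log(Dn).
\]
The argument can therefore be repeated, and $e_S(D^in)\ge(5/4)^ie_S(n)$ for all $i\ge1$. On the other hand, \eqref{eq:apriori} gives $e_S(D^in)=O(i^2)$ as $i\to\infty$, a contradiction. Thus $e_S(n)<4K_2\log n$ for all sufficiently large $n$.

For the lower bound, put $f(n)=\max\{-e_S(n),0\}$. Taking $n=\lfloor N/D\rfloor$ in \eqref{eq:recursion}, we get
\[
f(N)\le\tfrac12f(\lfloor N/D\rfloor)+K_2\log N
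\]
for all sufficiently large $N$. Choose $K_3\ge2K_2$ so large that $f(N)\le K_3\log N$ for the finitely many initial values of $N$. By induction, the same inequality holds for all larger $N$.
\end{proof}

\begin{lemma}\label{lem:general}
Every logarithmic sequence $(Z_n)$ satisfies $\E|Z_n-b(n)|=O(\log n)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:key} with $S$ as the first sequence and $Z$ as the second. With the corresponding constant $D$, Lemma \ref{lem:sphere} gives
\begin{equation}\label{eq:low}
e_Z(N)\ge e_S(\lfloor N/D\rfloor)-O(\log N)\ge-O(\log N).
\end{equation}
Next apply \eqref{eq:key} with $Z$ as the first sequence and $S$ as the second. With the corresponding constant $D'$, we have
\begin{equation}\label{eq:up}
e_Z(n)+\tfrac12\delta_Z(n)\le e_S(D'n)+O(\log n)\le O(\log n).
\end{equation}
Since $\delta_Z(n)\ge0$, inequalities \eqref{eq:low} and \eqref{eq:up} show that both $|e_Z(n)|$ and $\delta_Z(n)$ are $O(\log n)$. By Jensen's inequality, $\E|Z_n-\E Z_n|\le\delta_Z(n)$. Hence
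\[
\E|Z_n-b(n)|\le\delta_Z(n)+|e_Z(n)|=O(\log n).\qedhere
\]
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:main}}.
The first assertion follows from Lemmas \ref{lem:models} and \ref{lem:general}.

For the second, let $2\le j\le n$, and let $Y$ be the maximum of $j^2$ independent copies of $Z_n$. Apply Lemma \ref{lem:copies} with $W=Z$ and $N=K_1jn$. We have $\log N=O(\log n)$ and $b(N)-b(n)=O(\log n\log j)$. So Lemma \ref{lem:general} gives
\[
\E Y-b(n)\le O(\log n\log j).
\]
Also $\E(b(n)-Y)_+\le\E|Z_n-b(n)|=O(\log n)$. Hence there is a constant $B\ge1$, which we may take large enough for the first assertion, such that
\[
\E(Y-b(n))_+\le B\log n\log j .
\]
Put $p=\PP\bigl(Z_n>b(n)+2B\log n\log j\bigr)$. By Markov's inequality, $(1-p)^{j^2}\ge1/2$, and so $p\le j^{-2}$.

Given $0\le z\le\log n$, take $j=\lfloor e^{z/(2B)}\rfloor\le n$. If $j\ge2$, then
\[
\PP\bigl(Z_n>b(n)+z\log n\bigr)\le j^{-2}\le4e^{-z/B}.
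\]
If $j=1$, then $4e^{-z/B}>1$ and the bound is trivial. This completes the proof. \qed

\end{document}
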